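\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\El}{\mathcal{E}_\ell}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The extended $QQ$-system]{The extended $QQ$-system, mutations, and $q$-characters of simple modules}
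\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $Q\wt{Q}$-system of Frenkel and Hernandez to the whole Weyl group, for every symmetrizable Kac--Moody algebra $\g$. Namely, we prove that the simple modules attached to the Weyl group translates of the fundamental weights satisfy the extended $QQ$-system, in both the shifted and the Borel category $\OO$. In finite type this was conjectured by Frenkel and Hernandez, and it was known in rank two and in types $ADE$. The proof expresses the $\ell$-weight multiplicities of any simple module as ranks of residue forms attached to a quiver, and shows that their generating function is invariant under mutation. Combined with known results on cluster structures, this invariance also proves, in all finite types, the monoidal categorification conjecture of Geiss, Hernandez and Leclerc and Hernandez's Kazhdan--Lusztig type conjecture.
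\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper has two goals. The first is to prove that the $Q\wt{Q}$-system belongs to a family of relations between simple modules indexed by the Weyl group. The second is to show that these relations come from a property of all simple modules: their $q$-characters are compatible with quiver mutation.

The $Q\wt{Q}$-system was found by Masoero, Raimondo and Valeri \cite{MRV} in their study of affine opers. For a simple Lie algebra $\g$, Frenkel and Hernandez \cite{FH1} realized it in the Grothendieck ring of the category $\OO$ of \cite{HJ}, which consists of representations of the Borel subalgebra of $U_q(\widehat\g)$. Their variables $Q_i$ and $\wt{Q}_i$ are, up to normalization, classes of simple modules attached to the weights $\omega_i$ and $s_i\omega_i$. In \cite{FH3} they attached a simple module to every weight $w\omega_i$, where $w$ is in the Weyl group $W$. They conjectured a formula for its $q$-character, an \emph{extended $QQ$-system} whose case $w=e$ is the system of \cite{FH1}, and extended Baxter relations.

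The conjectures were proved in rank two in \cite{FH3}. Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes \cite{KLLPW}, working with shifted Yangians, recently established the extended $QQ$-system and the $q$-character formula in types $ADE$. In the other finite types, formal solutions of the system are studied in \cite{FH3,GHL2}, but they were not known to be simple classes in general. The case $w=e$ was extended to twisted types by Wang \cite{W}, and to symmetrizable Kac--Moody algebras by Hernandez and Negu\c{t} \cite{HN}, who expect the extended system to hold in that generality too.

We prove the extended $QQ$-system and the $q$-character formula \emph{for every symmetrizable Kac--Moody algebra and every $w\in W$} (Theorem \ref{main}). This covers the types $B_n$, $C_n$ ($n\geq 3$) and $F_4$, as well as all affine and indefinite $\g$. We do not treat twisted algebras.

Our starting point is the description of simple modules by iterated residues, due to Negu\c{t} \cite{N1,N3} and Hernandez--Negu\c{t} \cite{HN}; the underlying integral formula goes back to Enriquez \cite{E}. Near a given $\ell$-weight, the residue only involves a finite quiver. Hence it defines numbers $m_\nu(b)$ for any skew-symmetric integer matrix $b$ and any dimension vector $\nu$. The new ingredient is Theorem \ref{mut}: under mutation of $b$, these numbers transform like the coefficients of the $F$-polynomials of \cite{FZ,DWZ}. The proof is linear algebra over a polynomial ring. It trades the residues at one set of poles for those at the complementary set, a device familiar from Seiberg duality (see \cite{BPZ}, and \cite{GLY} for mutations in the setting of quiver Yangians). We then obtain the reflection operators of \cite{FH2} as limits of sequences of mutations. The link between reflections and such sequences is known from \cite{I,GHL1}.

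Theorem \ref{mut} has two further consequences. Geiss, Hernandez and Leclerc \cite{GHL1,GHL2} made the $QQ$-relations into exchange relations of a cluster algebra, and conjectured that all its cluster monomials are simple classes. This was open even in types $ADE$, and we deduce it from their limit formula in \cite{GHL2}. Using the results of Fujita, Hernandez, Oh and Oya \cite{FHOO2}, we also prove that the Kazhdan--Lusztig type algorithm of \cite{H1} computes the simple finite-dimensional modules in every finite type.

Section \ref{back} fixes the notation, and Section \ref{state} states the extended $QQ$-system. Section \ref{res} proves the mutation theorem and uses no representation theory. The $QQ$-system is proved in Section \ref{proof}, and the two further consequences in Section \ref{appl}.

\section{Background on shifted quantum affine algebras}\label{back}

\subsection{Monomials}

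Let $\g$ be the Kac--Moody algebra of a symmetrizable generalized Cartan matrix $(C_{ij})_{i,j\in I}$. Choose positive integers $d_i$ such that $d_{ij}=d_iC_{ij}=(\alpha_i,\alpha_j)$ is symmetric. Let $P_\Q$ be a rational weight space containing the linearly independent simple roots $\alpha_i$ and fundamental weights $\omega_i$. Coweights are linear forms on the root lattice, with $\langle\omega_i^\vee,\alpha_j\rangle=\delta_{ij}$. We fix $q=e^h\in\C^\times$, not a root of unity, and put $q_i=q^{d_i}$ and $[n]_+=\max(n,0)$.

Let $\MM$ be the group of \emph{monomials}
$$\Psi=[\lambda]\prod_{i\in I,\ a\in\C^\times}\Psi_{i,a}^{g_{i,a}},\qquad \lambda\in P_\Q,$$
where almost all the integers $g_{i,a}$ vanish and $[\lambda][\lambda']=[\lambda+\lambda']$. The weight of $\Psi$ is $\lambda$, and its degree is $\deg\Psi=\sum g_{i,a}\omega_i^\vee$. As an $\ell$-weight, $\Psi$ has the components $\Psi_i(z)=q^{(\lambda,\alpha_i)}\prod_a(1-az)^{g_{i,a}}$. Let $\MM^+$ be the monoid of monomials with all $g_{i,a}\geq0$.

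Let $\El$ be the ring of formal integer combinations of monomials whose weights lie in a finite union of cones $\lambda-\sum_i\Z_{\geq0}\alpha_i$, with finitely many monomials of each weight. We set
$$Y_{i,a}=[\omega_i]\frac{\Psi_{i,aq_i^{-1}}}{\Psi_{i,aq_i}},\qquad
P_{i,a}=\prod_{j\neq i}\ \prod_{s=0}^{-C_{ij}-1}\Psi_{j,aq_i^{C_{ij}+1+2s}},$$
\begin{equation}\label{A}
A_{i,a}^{-1}=[-\alpha_i]\prod_{j\in I}\frac{\Psi_{j,aq^{d_{ij}}}}{\Psi_{j,aq^{-d_{ij}}}}
=[-\alpha_i]\frac{\Psi_{i,aq_i^2}\,P_{i,aq_i^{-1}}}{\Psi_{i,aq_i^{-2}}\,P_{i,aq_i}},
\end{equation}
\begin{equation}\label{Sigma}
\Sigma_{i,a}=\sum_{r\geq0}\bigl(A_{i,a}A_{i,aq_i^{-2}}\cdots A_{i,aq_i^{-2(r-1)}}\bigr)^{-1}
=1+A_{i,a}^{-1}\Sigma_{i,aq_i^{-2}}.
\end{equation}

\subsection{Simple modules}\label{simple}

The shifted quantum affine algebras \cite{FT,H2,HN} have Drinfeld generators $x^\pm_{i,r}$ and commuting series $\phi_i^\pm(z)=\sum_r\phi^\pm_{i,r}z^r$. We write $x_j^-(p)=\sum_rp_rx^-_{j,r}$ for $p=\sum_r p_rt^r$. The relations that we compute with are
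\begin{align}
[x^+_{i,r},x^-_{j,s}]&=\delta_{ij}\frac{\phi^+_{i,r+s}-\phi^-_{i,r+s}}{q_i-q_i^{-1}},\label{r1}\\
\phi_i^\pm(z)\,x_j^-(p)&=x_j^-\bigl(\varphi_{ij}(z^{-1},t)\,p\bigr)\,\phi_i^\pm(z),\qquad
\varphi_{ij}(s,t)=-\frac{s-q^{d_{ij}}t}{t-q^{d_{ij}}s},\label{r2}
\end{align}
where $\varphi_{ij}(z^{-1},t)$ is expanded in powers of $z^{\pm1}$.

For $\Psi\in\MM$ of weight $\lambda$, the algebra with shift $\deg\Psi$ has a simple module $L^\sh(\Psi)$ of highest $\ell$-weight $\Psi$ \cite{H2,HN}. Its highest vector $v_\Psi$ is killed by the $x^+_{i,r}$, and $\phi_i^\pm(z)$ acts on it by the expansion of $\Psi_i(z)$ in $z^{\pm1}$. The module is spanned by products of the $x^-_{i,r}$ applied to $v_\Psi$. By simplicity, a vector of weight $\lambda-\beta$ is zero if and only if it is killed by all products of the $x^+_{i,r}$ of weight $\beta$.

The $q$-character $\chi_q$ records the dimensions of the generalized eigenspaces of the $\phi_i^+(z)$ in each weight space. As usual, we identify classes in the Grothendieck ring with their $q$-characters. We write
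$$\LL(\Psi)=\chi_q(L^\sh(\Psi))\in\El.$$

The Borel category $\OO$ also has a simple module $L(\Psi)$ of highest $\ell$-weight $\Psi$ \cite{HJ,N1}. By the main theorem of \cite{HN},
\begin{equation}\label{borel}
\chi_q(L(\Psi))=\chi^{\deg\Psi}\,\LL(\Psi),
\end{equation}
where $\chi^\mu$ is a power series in the $[-\alpha_i]$ with constant term $1$ that depends only on $\mu$. In finite type, by \cite{N2},
\begin{equation}\label{chimu}
\chi^\mu=\prod_{\alpha>0}(1-[-\alpha])^{-[\langle\mu,\alpha\rangle]_+}.
\end{equation}
These two formulas are only used to pass to the Borel category.

\subsection{The operators $T_j$ and $\Theta_j$}

Following \cite{FH2,FH3}, define group homomorphisms $T_j:\MM\to\MM$ and $\Theta_j:\MM\to\El^\times$. Both send $[\lambda]$ to $[s_j\lambda]$ and fix $\Psi_{l,a}$ for $l\neq j$, and
$$T_j(\Psi_{j,aq_j^2})=\Psi_{j,a}^{-1}P_{j,aq_j},\qquad
\Theta_j(\Psi_{j,aq_j^2})=\Psi_{j,a}^{-1}P_{j,aq_j}\Sigma_{j,a}.$$
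The map $T_j$ is bijective, and $\deg T_j\Psi=s_j\deg\Psi$. The elements of $\El$ whose termwise image under $T_j$ also lies in $\El$ form a subring $\El^j$. Applying $\Theta_j$ termwise gives a ring homomorphism $\Theta_j:\El^j\to\El$.

By \eqref{A}, $\Theta_j$ multiplies $Y_{j,aq_j}$ by $A_{j,a}^{-1}\Sigma_{j,aq_j^{-2}}/\Sigma_{j,a}$. Therefore, for $l\neq j$,
\begin{equation}\label{ThetaA}
\Theta_j(A_{j,aq_j^2}^{-1})=A_{j,a}\frac{\Sigma_{j,aq_j^2}}{\Sigma_{j,aq_j^{-2}}},\qquad
\Theta_j(A_{l,c}^{-1})=A_{l,c}^{-1}\prod_aA_{j,a}^{-1}\frac{\Sigma_{j,aq_j^{-2}}}{\Sigma_{j,a}}.
\end{equation}
The product runs over $a=cq_j^{C_{jl}+2s}$ with $0\leq s<-C_{jl}$. These are exactly the $a$ such that $\Psi_{l,c}$ occurs in $P_{j,aq_j}$. Omitting the factors $\Sigma$ gives the formulas for $T_j$.

The $T_j$ satisfy the braid relations. In finite type this is known \cite{C,FH3}, and the general case reduces to it as follows. We may view the $T_j$ as matrices over $\Q(\tau)$ in the basis $(\Psi_{l,1})_{l\in I}$, where $\tau$ is the shift $a\mapsto aq$. Let $i\neq j$ and $C_{ij}C_{ji}\leq3$. The operators $T_i-1$ and $T_j-1$ have rank one and kill the span of the $\Psi_{l,1}$ with $l\neq i,j$. Their images span a stable complement to it, because the relevant determinant equals $4-C_{ij}C_{ji}$ at $\tau=1$. So the relation can be checked modulo that span, where it is the relation in finite type of rank two.

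Thus $T_w$ is defined for $w\in W$ by any reduced word. The monomial
$$\Psi_{w\omega_i,a}=T_w(\Psi_{i,a})$$
depends only on $w\omega_i$ and $a$. In finite type it is the $\ell$-weight introduced in \cite{FH3}.

\section{The extended $QQ$-system}\label{state}

\subsection{Statement}

The $Q$-variables are the simple classes
$$Q_{w\omega_i,a}=\LL(\Psi_{w\omega_i,a}),\qquad \mathbf Q_{w\omega_i,a}=\chi_q(L(\Psi_{w\omega_i,a})).$$

\begin{thm}\label{main}
Let $\g$ be a symmetrizable Kac--Moody algebra and let $w\in W$.

{\rm (i)} For all $i\in I$ with $w\alpha_i>0$ and all $a\in\C^\times$,
\begin{multline}\label{QQ}
Q_{w\omega_i,aq_i^{-1}}\,Q_{ws_i\omega_i,aq_i}-[-w\alpha_i]\,Q_{w\omega_i,aq_i}\,Q_{ws_i\omega_i,aq_i^{-1}}\\
=\prod_{j\neq i}\ \prod_{s=0}^{-C_{ij}-1}Q_{w\omega_j,aq_i^{C_{ij}+1+2s}}.
\end{multline}

{\rm (ii)} If $w=s_{j_1}\cdots s_{j_n}$ is reduced and $M\in\MM^+$, then
$$\LL(T_wM)=\Theta_{j_1}\cdots\Theta_{j_n}(M),$$
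where each $\Theta_j$ is applied to an element of $\El^j$. In particular, for fixed $w$, every product of variables $Q_{w\omega_i,a}$ is the class of a simple module.
\end{thm}

The case $w\alpha_i<0$ of (i) is obtained by replacing $w$ with $ws_i$.

\begin{cor}\label{corB}
The Borel classes $\mathbf Q_{w\omega_i,a}$ satisfy \eqref{QQ} with the right hand side multiplied by
$$\kappa=\chi^{w\omega_i^\vee}\chi^{ws_i\omega_i^\vee}\prod_{j\neq i}\bigl(\chi^{w\omega_j^\vee}\bigr)^{C_{ij}}.$$
In finite type, $\kappa=(1-[-w\alpha_i])^{-1}$.
\end{cor}

We also obtain the extended Baxter relations conjectured in \cite{FH3}.

\begin{cor}\label{corTQ}
Let $\g$ be of finite type, $V$ a finite-dimensional $U_q(\widehat\g)$-module of type $1$, and $w\in W$. The substitution
$$Y_{i,a}\mapsto[w\omega_i]\,\mathbf Q_{w\omega_i,aq_i^{-1}}/\mathbf Q_{w\omega_i,aq_i}$$
in $\chi_q(V)$ yields the class of $V$.
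\end{cor}

\subsection{First examples}

For $w=e$ we have $\mathbf Q_{\omega_i,a}=[L^+_{i,a}]$ and $\mathbf Q_{s_i\omega_i,a}=[X_{i,aq_i^{-2}}]$ in the notation of \cite{FH1}. So Corollary \ref{corB} gives the $Q\wt{Q}$-system of \cite{FH1}, up to the constant normalizing $\wt{Q}_i$. The exact constant for $w=e$ was determined in \cite{HN}.

For $\g=\mathfrak{sl}_3$ we have $\Psi_{s_2s_1\omega_1,a}=\Psi_{2,aq^{-3}}^{-1}$. Theorem \ref{main}(ii) and \eqref{ThetaA} give
$$Q_{s_2s_1\omega_1,a}=\Psi_{2,aq^{-3}}^{-1}\sum_{r\geq0}\Sigma_{2,aq^{-2r-3}}\prod_{p=1}^r\bigl(A_{1,aq^{-2p}}A_{2,aq^{-2p-1}}\bigr)^{-1},$$
the known $q$-character of a negative prefundamental representation.

For $\g$ of type $A_1^{(1)}$, with $I=\{j,l\}$ and $d_j=d_l=1$, the system involves infinitely many families of modules. If $w=s_j\cdots s_i$ is reduced of length $n$, then
$$\Psi_{w\omega_i,a}=\prod_{r=0}^n\Psi_{l,aq^{-2r}}\prod_{r=1}^n\Psi_{j,aq^{-2r}}^{-1}.$$

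\section{Residues and mutations}\label{res}

\subsection{The numbers $m_\nu(b)$}

Let $V$ be a set of vertices with a distinguished element $0$, and let $b=(b_{vv'})$ be a skew-symmetric integer matrix indexed by $V$. A \emph{dimension vector} is a finitely supported map $\nu:V\to\Z_{\geq0}$ with $\nu_0=1$. We write $\epsilon_v$ for the standard basis vectors.

Given $\nu$, take a set $X$ with $\nu_v$ elements of color $v$ for each $v$. The element of color $0$ is also called $0$. Let $\SG_X$ be the group of color-preserving permutations. For $e,f\in X$, we write $b_{ef}$ for the entry of $b$ at their colors. Attach a variable $u_e$ to each $e\neq0$, and put $u_0=0$.

By an \emph{order} we mean a total order $<$ on $X$ with least element $0$. Let $h$ be a meromorphic germ at the origin whose poles lie on the hyperplanes $u_e=u_f$. We denote by $\Res_<h$ the integral of $h\prod_{e\neq0}du_e/2\pi\sqrt{-1}$ over a small torus whose radii $|u_e|$ increase along $<$. Equivalently, we expand $(u_e-u_f)^{-1}$ in powers of $u_f/u_e$ for $f<e$, and take the coefficient of $\prod_{e\neq 0} u_e^{-1}$.

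Choose germs $\zeta_{vv'}(s,t)=(s-t)^{n_{vv'}}\eta_{vv'}(s,t)$, where the $\eta_{vv'}$ are holomorphic units at the origin and
$$n_{vv'}\geq0,\qquad n_{vv}=0,\qquad n_{vv'}-n_{v'v}=b_{vv'}.$$
For $e\neq f$ of colors $v,v'$, put $\zeta_{ef}=\zeta_{vv'}(u_e,u_f)$. For two orders, put
\begin{equation}\label{K}
K_{<,<'}=\prod_{f<e,\ f<'e}\frac{\zeta_{ef}}{\zeta_{fe}}=\frac{\zeta_<\,\zeta_{<'}}{\prod_{e\neq f}\zeta_{ef}},
\qquad\text{where}\quad\zeta_<=\prod_{f<e}\zeta_{ef}.
\end{equation}
Consider the direct sum, over all orders, of copies of the ring of holomorphic germs in the $u_e$. We write $p_<$ for the germ $p$ placed in the summand $<$. The group $\SG_X$ acts by permuting both the variables and the orders, and it preserves the bilinear form
\begin{equation}\label{form}
\langle p_<,p'_{<'}\rangle=\Res_<(pp'K_{<,<'})=\Res_{<'}(pp'K_{<,<'}).
\end{equation}
The two residues are equal because $K_{<,<'}$ only involves pairs on which the two orders agree.

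\begin{defi}
Let $m_\nu(b)$ be the rank of the form \eqref{form} on the subspace of $\SG_X$-anti-invariant vectors.
\end{defi}

Clearly $m_\nu(b)$ depends only on the restriction of $b$ to the support of $\nu$.

\begin{lem}\label{basic}
{\rm (i)} The number $m_\nu(b)$ is finite and independent of the choice of the $\zeta_{vv'}$. The form vanishes on a power of the maximal ideal, so germs may be replaced by polynomials.

{\rm (ii)} We have $m_{\epsilon_0}(b)=1$ and $m_{\epsilon_0+\epsilon_v}(b)=[-b_{v0}]_+$.

{\rm (iii)} Suppose that the support of $\nu$ is $S\sqcup S'$, with $S\neq\emptyset$, $0\in S'$, and $b_{vv'}\geq0$ for all $v\in S$, $v'\in S'$. Then $m_\nu(b)=0$.
\end{lem}

\begin{proof}
Lowering both $n_{vv'}$ and $n_{v'v}$ by one changes the ratio $\zeta_{ef}/\zeta_{fe}$ by a sign, which can be absorbed into $\eta_{vv'}$. So we may assume $n_{vv'}=[b_{vv'}]_+$. The units multiply $K_{<,<'}$ by $\eta_<\eta_{<'}/\prod_{e\neq f}\eta_{ef}$. This amounts to applying $\SG_X$-equivariant automorphisms to the two arguments of the form, so it does not change the rank. When all units equal $1$, the kernels are homogeneous, and monomials of large degree pair to zero with everything. This proves (i).

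Part (ii) is immediate. For (iii), let $e$ be the least element for $<$ whose color is in $S$. The integrand is holomorphic in $u_e$ inside its contour, so the form is zero.
\end{proof}

\subsection{The mutation theorem}

Fix a vertex $k\neq0$. The mutation $b'$ of $b$ at $k$ is given by $b'_{vv'}=-b_{vv'}$ if $k\in\{v,v'\}$, and otherwise by
\begin{equation}\label{bmut}
b'_{vv'}=b_{vv'}+[b_{vk}]_+[b_{kv'}]_+-[b_{v'k}]_+[b_{kv}]_+.
\end{equation}

\begin{thm}\label{mut}
Let $\nu$ be a dimension vector with $\nu_k=0$. Put
$$F(y)=\sum_{n\geq0}m_{\nu+n\epsilon_k}(b)\,y^n,\qquad\delta=\sum_v[b_{vk}]_+\nu_v,$$
and define $F'$, $\delta'$ in the same way from $b'$. Then $F$ is a polynomial of degree at most $\delta$, and
\begin{equation}\label{Fmut}
F(y)=y^{\delta'}(1+y)^{\delta-\delta'}F'(y^{-1}).
\end{equation}
\end{thm}

Let $X$ be the colored set of $\nu$, let $R=\C[u_e]_{e\neq0}$, and let $\K$ be its field of fractions. For $A\subset X$ put
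$$G_A(z)=\prod_{e\in A}(z-u_e)^{[b_{ke}]_+}\prod_{e\notin A}(z-u_e)^{[b_{ek}]_+},\qquad D=G_\emptyset,\qquad N=G_X.$$
The polynomials $D$ and $N$ are monic of degrees $\delta$ and $\delta'$. They are $\SG_X$-invariant and have no common root. We equip $E=\K[z]/(D)$ with the symmetric form
$$(h,h')=\sum_{x:\,D(x)=0}\operatorname{res}_{z=x}\frac{h(z)h'(z)}{N(z)D(z)}\,dz,$$
and extend it to $\bigwedge^nE$ by determinants. Let $\II_<$ be the ideal of $R[z]$ generated by the $G_A$, where $A$ runs over the initial segments of $<$, including $\emptyset$ and $X$. Let $\Lambda_<$ be its image in $E$.

Passing to $b'$ exchanges $N$ and $D$ and replaces $G_A$ by $ND/G_A$. We denote the resulting objects by $E'$, $(\ ,\ )'$, $\II'_<$ and $\Lambda'_<$.

First we integrate out the variables of color $k$.

\begin{lem}\label{step1}
The number $m_{\nu+n\epsilon_k}(b)$ is the rank of the form
\begin{equation}\label{wedge}
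\langle\xi_<,\xi'_{<'}\rangle=\Res_<\bigl(K_{<,<'}\cdot(\xi,\xi')\bigr)
\end{equation}
on the $\SG_X$-anti-invariants of $\bigoplus_<\bigwedge^n\Lambda_<$. Here $K_{<,<'}$ is the kernel for $X$, with any admissible choice of the $\zeta_{vv'}$ for $v,v'\neq k$.
\end{lem}

\begin{proof}
Add to $X$ elements of color $k$ with variables $z_1,\dots,z_n$. Take $\zeta_{kv}(z,u)=(z-u)^{[b_{kv}]_+}$ and $\zeta_{vk}(u,z)=(z-u)^{[b_{vk}]_+}$. An order $\prec$ on the enlarged set induces an order $<$ on $X$. Let $A_r\subset X$ be the set of elements preceding $z_r$. With similar notation for $\prec'$, formula \eqref{K} gives
$$K_{\prec,\prec'}=K_{<,<'}\prod_{r=1}^n\frac{G_{A_r}(z_r)\,G_{A'_r}(z_r)}{N(z_r)D(z_r)}.$$
In $\Res_\prec$, the contour of $z_r$ encloses exactly the $u_e$ with $e\in A_r$. The poles of $G_{A_r}/ND$ inside this contour are roots of $D$, and those outside are roots of $N$. So integration over $z_r$ computes the form $(\ ,\ )$.

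It follows that the form for the enlarged set is pulled back along the map
$$p_\prec\mapsto\Bigl(p\prod_rG_{A_r}(z_r)\Bigr)_<\in\bigoplus_<E^{\otimes n}.$$
This map is $\SG_X\times\SG_n$-equivariant. Its image is $\bigoplus_<\Lambda_<^{\otimes n}$, because the $A_r$ are arbitrary nonempty initial segments and $G_\emptyset=0$ in $E$. Taking $\SG_n$-anti-invariants gives \eqref{wedge} up to a nonzero scalar.
\end{proof}

Next we describe the lattices $\Lambda_<$. Put $\Omega=1\wedge z\wedge\dots\wedge z^{\delta-1}$ and
$$\Delta_<=\prod_{f<e}(u_e-u_f)^{[b_{ek}]_+[b_{kf}]_+},\qquad\Delta=\prod_{e\neq f}(u_e-u_f)^{[b_{ek}]_+[b_{kf}]_+}.$$

\begin{lem}\label{step2}
{\rm (i)} The $R$-module $\Lambda_<$ is free of rank $\delta$. Its dual lattice $\Lambda_<^\vee$ for the form $(\ ,\ )$ is the image of $\II'_<$ in $E$.

{\rm (ii)} We have $\bigwedge^\delta\Lambda_<=R\,\Delta_<\Omega$ and $(\Omega,\Omega)=\pm\Delta^{-1}$.
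\end{lem}

\begin{proof}
List the linear factors $\ell_1,\dots,\ell_{\delta+\delta'}$ of $ND$, with multiplicity, following the order $<$. Let $\DD$ be the set of indices of the factors of $D$. For $0\leq s\leq\delta+\delta'$, put
$$G_s=\prod_{t\leq s,\ t\notin\DD}\ell_t\prod_{t>s,\ t\in\DD}\ell_t,\qquad G'_s=ND/G_s.$$
Then $G_0=G'_{\delta+\delta'}=D$, and
\begin{equation}\label{ratio}
\frac{G_s}{G_{s-1}}=\frac{G'_{s-1}}{G'_s}=\begin{cases}\ell_s&\text{if }s\notin\DD,\\ \ell_s^{-1}&\text{if }s\in\DD.\end{cases}
\end{equation}
The $G_s$ generate $\II_<$. Indeed, they include the generators $G_A$, and within a block of equal factors each $G_s$ is a multiple of the polynomial at one end of the block. Likewise the $G'_s$ generate $\II'_<$. Since $R[z]=R\oplus\ell_sR[z]$, increasing and decreasing induction on $s$ with \eqref{ratio} give, respectively,
$$\II_<=(D)+\sum_{s\in\DD}R\,G_s,\qquad\II'_<=(D)+\sum_{t\in\DD}R\,G'_{t-1}.$$

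For $s,t\in\DD$, the pairing $(G_s,G'_{t-1})$ is the sum of the residues of $G_s/G_{t-1}$ at the roots of $D$. If $s<t$, this function has no pole there, and the pairing is $0$. If $s\geq t$, all its finite poles are roots of $D$. The pairing is then the coefficient of $z^{-1}$ at infinity, which lies in $R$ and equals $1$ for $s=t$. So the matrix of pairings is unitriangular over $R$, which proves (i).

The polynomials $H_s=\prod_{t>s,\,t\in\DD}\ell_t$, for $s\in\DD$, are monic of degrees $0,\dots,\delta-1$. So their wedge product is $\pm\Omega$. In this basis of $E$, multiplication by $z$ is triangular, and its diagonal entry at $H_s$ is the root $x_s$ of $\ell_s$. Hence the matrix expressing the $G_s$, $s\in\DD$, in this basis is triangular with diagonal entries $\prod_{t<s,\,t\notin\DD}\ell_t(x_s)$. Their product is $\Delta_<$.

Finally, the form $\sum\operatorname{res}(hh'dz/D)$ has an anti-triangular Gram matrix in the monomial basis, with determinant $\pm1$. Multiplication by $N$ on $E$ has determinant $\prod_{s\in\DD}N(x_s)=\Delta$. Therefore $(\Omega,\Omega)=\pm\Delta^{-1}$.
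\end{proof}

\begin{proof}[Proof of Theorem \ref{mut}]
The degree bound follows from Lemma \ref{step1}. Mutation is an involution, and \eqref{Fmut} is equivalent to the same identity with $b$ and $b'$ exchanged. So we may assume $\delta\geq\delta'$. Fix $0\leq n\leq\delta$.

Define $*:\bigwedge^nE\to\bigwedge^{\delta-n}E$ by $\xi\wedge\theta=(*\xi,\theta)\,\Omega$. Computing in an orthogonal basis gives $(\xi,\xi')=(\Omega,\Omega)(*\xi,*\xi')$. By Lemma \ref{step2}, the maps $\xi\mapsto\bar\xi=\Delta_<^{-1}{*\xi}$ form an $\SG_X$-equivariant isomorphism
$$\bigoplus_<\textstyle\bigwedge^n\Lambda_<\ \simeq\ \displaystyle\bigoplus_<\textstyle\bigwedge^{\delta-n}\Lambda_<^\vee.$$
It satisfies, with a sign independent of the orders,
\begin{equation}\label{newK}
K_{<,<'}\cdot(\xi,\xi')=\pm K'_{<,<'}\cdot(\bar\xi,\bar\xi'),\qquad K'_{<,<'}=K_{<,<'}\frac{\Delta_<\Delta_{<'}}{\Delta}.
\end{equation}
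By \eqref{K}, $K'$ is the kernel obtained by adding $[b_{vk}]_+[b_{kv'}]_+$ to $n_{vv'}$. By \eqref{bmut}, this is an admissible choice for $b'$.

It remains to compare $\Lambda_<^\vee$ with $\Lambda'_<$. Let $R[z]_d$ denote the polynomials of degree less than $d$. The ideal $\II'_<$ contains the monic polynomials $D$ and $N$. Division with remainder therefore identifies $\Lambda_<^\vee$ with $\II'_<\cap R[z]_\delta$ and $\Lambda'_<$ with $\II'_<\cap R[z]_{\delta'}$, and gives
$$\Lambda_<^\vee=\Lambda'_<\oplus U,\qquad U=N\cdot R[z]_{\delta-\delta'}.$$
The residues of a rational function of degree at most $-2$ add up to zero. This yields the following three facts, none of which involves the order.
\begin{itemize}
\item On $R[z]_{\delta'}$ we have $(h,h')=-(h,h')'$, since $\deg hh'\leq\delta+\delta'-2$.
\item $R[z]_{\delta'}$ is orthogonal to $U$, since $(h,Nh')$ is the sum of all residues of $hh'/D$, and $\deg hh'\leq\delta-2$.
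\item $(Nz^r,Nz^s)$ is the coefficient of $z^{-1}$ in $z^{r+s}N/D$ at infinity. It lies in $R^{\SG_X}$, vanishes for $r+s<\delta-\delta'-1$, and equals $1$ for $r+s=\delta-\delta'-1$.
\end{itemize}
By the second fact, the decomposition
$$\textstyle\bigwedge^{\delta-n}\Lambda_<^\vee=\displaystyle\bigoplus_r\textstyle\bigwedge^{\delta-n-r}\Lambda'_<\otimes_R\bigwedge^rU$$
is orthogonal, also between different orders. By the third, $\bigwedge^rU$ has two mutually dual $R$-bases made of $\SG_X$-invariant vectors. Use one basis in the first argument of the form and the other in the second. By the first fact and \eqref{newK}, the $r$th summand then splits into $\binom{\delta-\delta'}{r}$ copies of the form \eqref{wedge} for $b'$, up to sign. Lemma \ref{step1} gives
$$m_{\nu+n\epsilon_k}(b)=\sum_{r=0}^{\delta-n}\binom{\delta-\delta'}{r}\,m_{\nu+(\delta-n-r)\epsilon_k}(b').$$
Both sides of \eqref{Fmut} are polynomials of degree at most $\delta$, and this is the equality of their coefficients.
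\end{proof}

\subsection{Cluster expansions}\label{clus}

Attach variables $y_v$ to all vertices, including $0$, and let them mutate by the rule of \cite{FZ}:
\begin{equation}\label{ymut}
y'_k=y_k^{-1},\qquad y'_v=y_v\,y_k^{[b_{kv}]_+}(1+y_k)^{-b_{kv}}\quad(v\neq k).
\end{equation}

\begin{cor}\label{iter}
Let $J\subset V\setminus\{0\}$. Consider $\sum_\nu m_\nu(b)\,y^\nu$, where $\nu$ runs over the dimension vectors with prescribed values outside $J$. If this sum is finite, then it stays finite and keeps its value under any finite sequence of mutations of $(b,y)$ at vertices of $J$.
\end{cor}

\begin{proof}
For one mutation, group together the terms that differ only in $\nu_k$. If $\nu_k=0$, then $y'^{\,\nu}=y^\nu y_k^{\delta'}(1+y_k)^{\delta-\delta'}$. So \eqref{Fmut} says that $y^\nu F(y_k)=y'^{\,\nu}F'(y'_k)$.
\end{proof}

Now let $(b,x)$ be a seed of a skew-symmetric cluster algebra with a locally finite quiver, possibly with frozen vertices. Put $\hat y_v=\prod_{v'}x_{v'}^{b_{v'v}}$. For a finitely supported integer vector $g$, adjoin a vertex $0$ with $b_{v0}=g_v$, and denote the resulting numbers by $m_\nu(b,g)$. Consider
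\begin{equation}\label{Phi}
x^g\sum_\nu m_\nu(b,g)\prod_{v\neq0}\hat y_v^{\,\nu_v},
\end{equation}
where $\nu$ vanishes on the frozen vertices.

\begin{cor}\label{cluster}
If the sum \eqref{Phi} is finite, then its expansion in any other seed is again of the form \eqref{Phi}. A cluster monomial with $g$-vector $g$ has the $F$-polynomial $\sum_\nu m_\nu(b,g)\prod_{v\neq0}y_v^{\nu_v}$.
\end{cor}

\begin{proof}
Regard $0$ as a frozen vertex with $x_0=1$, so that $\hat y_0=x^g$. The $\hat y_v$ mutate by \eqref{ymut} \cite[Proposition 3.9]{FZ}, so the first claim follows from Corollary \ref{iter}. In its own seed, a cluster monomial is $x^g$ with $g\geq0$, which equals \eqref{Phi} by Lemma \ref{basic}(iii). The second claim follows by applying the first with principal coefficients.
\end{proof}

In particular, this recovers the positivity theorem of Lee and Schiffler \cite{LS}.

\section{Proof of the extended $QQ$-system}\label{proof}

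\subsection{A $q$-character formula}

For $\Psi\in\MM$ with exponents $g_{i,a}$, define a skew-symmetric matrix $b(\Psi)$ on $\{0\}\sqcup(I\times\C^\times)$ by
$$b_{(i,a),(j,c)}=\delta_{a,cq^{d_{ij}}}-\delta_{a,cq^{-d_{ij}}},\qquad b_{(i,a),0}=g_{i,a}.$$
Its restriction $b^\circ$ to $I\times\C^\times$ is the matrix of the quiver of Hernandez and Leclerc \cite{HL}. We write $A^{-\nu}=\prod_{v\neq0}A_v^{-\nu_v}$. The following is a version of the residue description in \cite{N1,HN}. We prove it in the form that we need.

\begin{prop}\label{char}
For every $\Psi\in\MM$,
\begin{equation}\label{qchar}
\LL(\Psi)=\sum_\nu m_\nu(b(\Psi))\,\Psi A^{-\nu}.
\end{equation}
The sum has finitely many nonzero terms of each weight.
\end{prop}

\begin{proof}
Let $\lambda$ be the weight of $\Psi$. Take a finite set $Z$ with labels $i(e)\in I$, and put $\beta=\sum_{e\in Z}\alpha_{i(e)}$. Let $\SG$ be the group of label-preserving permutations of $Z$. It acts on $\mathcal P=\bigoplus_<\C[t_e^{\pm1}]_{e\in Z}$, where the sum is over total orders on $Z$.

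For $p=\prod t_e^{r_e}$, let $x^\pm_<(p)$ be the product of the $x^\pm_{i(e),r_e}$, where the least element acts first in $x^-_<$ and last in $x^+_<$. The map $p_<\mapsto x^-_<(p)v_\Psi$ is $\SG$-invariant, so it sends $\mathcal P^\SG$ onto the weight space of weight $\lambda-\beta$. We claim that
$$x^+_{<'}(p')\,x^-_<(p)\,v_\Psi=\prod_e(q_{i(e)}-q_{i(e)}^{-1})^{-1}\sum_{\sigma\in\SG}\{p_<,\sigma(p'_{<'})\}\,v_\Psi,$$
where
\begin{equation}\label{glob}
\{p_<,p'_{<'}\}=\int pp'\prod_{f<e,\ f<'e}\varphi_{i(e)i(f)}(t_e,t_f)\prod_e\Psi_{i(e)}(t_e^{-1})\frac{dt_e}{t_e}.
\end{equation}
Here $\int$ means taking the sum of all residues in $\C^\times$ in each variable, in decreasing order for $<'$, the remaining variables being generic.

Indeed, by \eqref{r1} the first $x^+$ to act is contracted with some $x^-$, indexed by $e$, say. By \eqref{r2}, moving the resulting $\phi^\pm_{i(e)}(z)$ to $v_\Psi$ produces the two expansions of
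$$h(z)=\Psi_{i(e)}(z)\prod_{f<e}\varphi_{i(e)i(f)}(z^{-1},t_f).$$
The difference of their coefficients at $z^r$ is the sum of the residues of $t^rh(t^{-1})\,dt/t$ in $\C^\times$. We remove $e$ and repeat. The choices of contractions are indexed by $\SG$, and the claim follows. By Section \ref{simple}, the weight space is thus the quotient of $\mathcal P^\SG$ by the kernel of the form \eqref{glob}.

We now localize. At each step, the poles in $t_e$ lie at fixed points or at points $q^{-d_{i(e)i(f)}}t_f$ with $f<'e$. Choosing the contours one after another, from the least element for $<'$ upwards, we write \eqref{glob} as a sum of integrals over small tori centered at points $\mathbf a\in(\C^\times)^Z$, with radii rapidly increasing along $<'$. A point contributes only if each $a_e$ is a pole of $\Psi_{i(e)}(t^{-1})$ or equals $q^{-d_{i(e)i(f)}}a_f$ for some $f<'e$. So only finitely many points contribute.

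Near $\mathbf a$, put $t_e=a_e(1+u_e)$ and give $e$ the color $(i(e),a_e)$. We have
$$\varphi_{i(e)i(f)}(t_e,t_f)=-\zeta_{ef}/\zeta_{fe},\qquad\zeta_{ef}=t_e-q^{d_{i(e)i(f)}}t_f.$$
The germ $\zeta_{ef}$ equals $a_e(u_e-u_f)$ if $a_e=q^{d_{i(e)i(f)}}a_f$, and is a unit otherwise. Moreover, $\Psi_{i(e)}(t_e^{-1})/(1+u_e)$ is a unit times $u_e^{g_{i(e),a_e}}$. Hence the local term is the form \eqref{form} for $b(\Psi)$, multiplied by the sign $(-1)^{\binom{|Z|}2}\sgn(<)\sgn(<')$. Here signs of orders are taken relative to a fixed order. Rescaling the summand $<$ by $\sgn(<)$ makes this sign constant and turns invariants into anti-invariants.

By Lemma \ref{basic}(i) and the Chinese remainder theorem, the form \eqref{glob} factors through the orthogonal sum of the local forms, and $\mathcal P$ maps onto the relevant jets. The $\SG$-orbits of points $\mathbf a$ correspond to the dimension vectors $\nu$ of weight $\beta$, and the stabilizer of a point is its group of color-preserving permutations. So the weight space is a direct sum of spaces of dimensions $m_\nu(b(\Psi))$.

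Finally, by \eqref{r2}, $\phi_i^+(z)$ acts as multiplication by $\Psi_i(z)\prod_e\varphi_{i,i(e)}(z^{-1},t_e)$. Since $\varphi_{ij}(z^{-1},a)$ is the $i$th component of $A_{j,a}^{-1}$, the summand $\nu$ has $\ell$-weight $\Psi A^{-\nu}$.
\end{proof}

\subsection{Reflections}

\begin{prop}\label{refl}
Let $j\in I$, and let $\Psi\in\MM$ satisfy $g_{j,a}\geq0$ for all $a$. Then $\LL(\Psi)\in\El^j$ and $\Theta_j\LL(\Psi)=\LL(T_j\Psi)$.
\end{prop}

\begin{proof}
Fix a dimension vector $\bar\nu$ that vanishes on $\{j\}\times\C^\times$, and let $\{0\}\sqcup S$ be its support. The \emph{$\bar\nu$-part} of \eqref{qchar} is the sum of the terms for which $\nu$ agrees with $\bar\nu$ outside $\{j\}\times\C^\times$.

A \emph{string} is a set of vertices $(j,aq_j^{2r})$, $1\leq r\leq n$. Let $J$ be a finite union of strings lying in distinct cosets of $q_j^{2\Z}$. We take $J$ large enough to contain $(j,a)$ and $(j,aq_j^{-2})$ whenever $(j,a)$ is adjacent to $\{0\}\sqcup S$ in $b(T_j\Psi)$. Let $b$ be the restriction of $b(T_j\Psi)$ to $\{0\}\sqcup S\sqcup J$. We mutate once at each vertex of each string, in increasing order of $r$. Distinct strings are not adjacent, so they can be treated separately.

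Label one string by $1,\dots,n$. Then $b_{r+1,r}=1$ and $b_{r0}=-\gamma_r$, where $\gamma_r=g_{j,aq_j^{2r+2}}\geq0$. For $v=(l,c)\in S$, the column $(b_{rv})_r$ is either zero or $\epsilon_s-\epsilon_t$ with $1<s<t\leq n$. In the latter case the vertices $s,\dots,t-1$ are those occurring in the product in \eqref{ThetaA}. Define
$$\sigma_0=1,\qquad\sigma_r=1+y_r\sigma_{r-1}\quad(1\leq r\leq n),\qquad\sigma_{n+1}=1.$$
By induction using \eqref{bmut} and \eqref{ymut}, the following hold just before the mutation at $r$:
\begin{itemize}
\item $b_{r\pm1,r}=1$ for the neighbors of $r$ in the string, and $b_{r0}=-\gamma_r$;
\item the variable at $r$ equals $y_r\sigma_{r-1}$;
\item $b_{rv}=1$ if $s\leq r<t$, and $b_{rv}=0$ otherwise.
\end{itemize}
For the last point, note that the mutation at $r$ adds $[b_{rv}]_+$ to $b_{r\pm1,v}$. So for $s\leq r<t$ it turns the column of $v$ into $\epsilon_{s-1}-\epsilon_r+\epsilon_{r+1}-\epsilon_t$.

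After the whole string has been mutated, the entries within the string and within $S$ have their initial values. The column of $v$ has become $\epsilon_{s-1}-\epsilon_{t-1}$, the entry $b_{r0}$ has become $\gamma_r$, and $b_{v0}$ has decreased by $\gamma_s+\dots+\gamma_{t-1}$. The variables have become
\begin{equation}\label{yfin}
y'_r=\frac{\sigma_{r+1}}{y_r\sigma_{r-1}},\qquad
y'_v=y_v\prod_{r=s}^{t-1}\frac{y_r\sigma_{r-1}}{\sigma_r},\qquad
y'_0=y_0\prod_r\sigma_r^{\gamma_r}.
\end{equation}
Let $(b',y')$ be the result for all the strings. By the definition of $T_j$, renaming each vertex $(j,a)$ as $(j,aq_j^2)$ identifies $b'$ with a restriction of $b(\Psi)$.

The degree bound of Theorem \ref{mut} shows that $m_\nu(b)\neq0$ implies $\nu_r\leq\nu_{r+1}+\gamma_r+\sum_{v\in S}\nu_v$, with $\nu_{n+1}=0$. Hence Corollary \ref{iter} applies and gives an identity of finite sums
\begin{equation}\label{slice}
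\sum_\nu m_\nu(b)\,y^\nu=\sum_\nu m_\nu(b')\,y'^{\,\nu},
\end{equation}
where $\nu$ agrees with $\bar\nu$ outside $J$.

We next bound the right hand side independently of $J$. Let $\rho_r$ be the sum of the $\bar\nu_v$ over those $v\in S$ for which $s\leq r<t$. By \eqref{yfin}, $y'^{\,\nu}$ equals $y^{\bar\nu}\prod_{r\in J}y_r^{\rho_r-\nu_r}$ times a product of powers of the $\sigma_r$. Let one $y_r$ tend to $0$ through positive values, with all other variables equal to $1$. The left hand side of \eqref{slice} stays bounded, and all terms on the right are nonnegative. Therefore $\nu_r\leq\rho_r$ whenever $m_\nu(b')\neq0$. In particular $\nu_n=0$ in these terms.

As $J$ is arbitrarily large, the $\bar\nu$-part of $\LL(\Psi)$ is finite. By \eqref{ThetaA} and the bound just proved, $T_j$ maps each of its monomials to $T_j\Psi$ times a product of factors $A_v^{-1}$. This holds for every $\bar\nu$, so $\LL(\Psi)\in\El^j$.

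Finally, substitute $y_0=T_j\Psi$ and $y_v=A_v^{-1}$ for $v\neq0$ in \eqref{slice}, and let $J$ grow. The left hand side converges, weight by weight, to the $\bar\nu$-part of $\LL(T_j\Psi)$. The polynomial $\sigma_r$ at a fixed vertex $(j,a)$ converges to $\Sigma_{j,a}$. Comparing \eqref{yfin} with \eqref{ThetaA}, we see that $y'_0\to\Theta_j\Psi$ and, after the renaming, $y'_v\to\Theta_j(A_v^{-1})$ for every fixed $v\neq0$. So the right hand side converges to the image under $\Theta_j$ of the $\bar\nu$-part of $\LL(\Psi)$. Summing over $\bar\nu$ finishes the proof.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We prove (ii) by induction on the length of $w$. For $w=e$ it says that $\LL(M)=M$, which follows from Proposition \ref{char} and Lemma \ref{basic}(iii). Assume (ii) for $w$, and let $s_jw>w$. By Proposition \ref{refl}, it is enough to show that the exponents of the $\Psi_{j,c}$ in $T_w\Psi_{i,a}$ are nonnegative.

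By Proposition \ref{char} and Lemma \ref{basic}(ii), the weight space of $L^\sh(\Psi)$ lying $\alpha_j$ below the top has dimension $\sum_c[-g_{j,c}]_+$. By the induction hypothesis, $M\mapsto\LL(T_wM)$ is multiplicative on $\MM^+$. So for $\Psi=T_wM$ this dimension is additive in $M$. Now $[-g-g']_+\leq[-g]_++[-g']_+$, with strict inequality when $gg'<0$. Hence $\Psi_{j,1}$ cannot occur with opposite signs in $T_w\Psi_{i,a}$ and $T_w\Psi_{i,a'}$.

Since $T_w$ commutes with shifts of the spectral parameter, the nonzero exponents of the $\Psi_{j,c}$ in $T_w\Psi_{i,a}$ therefore all have the same sign. Their sum is $\langle\omega_i^\vee,w^{-1}\alpha_j\rangle$, which is nonnegative because $s_jw>w$. This proves (ii).

In particular $Q_{\omega_i,a}=\Psi_{i,a}$ and $Q_{s_i\omega_i,a}=\Theta_i(\Psi_{i,a})$. By \eqref{A} and \eqref{Sigma}, the left hand side of \eqref{QQ} for $w=e$ equals
$$P_{i,a}\bigl(\Sigma_{i,aq_i^{-1}}-A_{i,aq_i^{-1}}^{-1}\Sigma_{i,aq_i^{-3}}\bigr)=P_{i,a},$$
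as required. Now let $w=s_{j_1}\cdots s_{j_n}$ be reduced and $w\alpha_i>0$, so that $s_{j_1}\cdots s_{j_n}s_i$ is reduced too. Apply the ring homomorphisms $\Theta_{j_n},\dots,\Theta_{j_1}$ in turn to the relation for $w=e$. By (ii), at each step every factor lies in the domain, and the result is \eqref{QQ}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The first claim follows from \eqref{borel}. In finite type, let $\alpha>0$ and write $\beta=w^{-1}\alpha=\sum_j\beta_j\alpha_j$. By \eqref{chimu}, the exponent of $(1-[-\alpha])^{-1}$ in $\kappa$ is
$$[\beta_i]_++[(s_i\beta)_i]_++\sum_{j\neq i}C_{ij}[\beta_j]_+.$$
Since $(s_i\beta)_i=-\beta_i-\sum_{j\neq i}C_{ij}\beta_j$, this vanishes when the roots $\beta$ and $s_i\beta$ have the same sign. Otherwise $\beta=\alpha_i$, because $w\alpha_i>0$, and the exponent is $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corTQ}]
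We argue as in \cite{FH2,FH3}. For each $j$, $\chi_q(V)$ is a polynomial in the $Y_{l,a}^{\pm1}$ with $l\neq j$ and the $Y_{j,a}(1+A_{j,aq_j}^{-1})$ \cite{FM}. These elements are fixed by $\Theta_j$, by \eqref{Sigma} and \eqref{ThetaA}. Write $M\chi_q(V)=\sum_rM_r$ with $M,M_r\in\MM^+$. Theorem \ref{main}(ii) gives $\LL(T_wM)\chi_q(V)=\sum_r\LL(T_wM_r)$. By multiplicativity, this is the claim with $Q$ in place of $\mathbf Q$. The factors $\chi^\mu$ of \eqref{borel} cancel in the ratios.
\end{proof}

\section{Cluster monomials and $(q,t)$-characters}\label{appl}

In this section $\g$ is of finite type. Each of the two theorems combines Corollary \ref{cluster} and Proposition \ref{char} with results from the literature, which we state first.

\subsection{Monoidal categorification}

Let $\Gamma\subset I\times q^\Z$ be a connected component of the quiver of $b^\circ$. In \cite{GHL1,GHL2}, a cluster algebra $\mathcal A_{w_0}$ is embedded in the Grothendieck ring of the shifted category $\OO$. Its initial cluster variables are formal solutions of \eqref{QQ}, up to factors $[\lambda]$. We use the theorems of \cite{GHL2} on stabilized $g$-vectors and limits of cluster expansions, with signs chosen so that $\hat y_v$ corresponds to $A_v^{-1}$. They provide a sequence of seeds of $\mathcal A_{w_0}$, with vertex set $\Gamma$ and matrices $b^{(n)}$, such that:
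\begin{itemize}
\item[(a)] On any finite subset of $\Gamma$, $b^{(n)}$ agrees with $b^\circ$ for large $n$.
\item[(b)] The $g$-vectors of a cluster monomial in these seeds are equal to a fixed vector $g$ for large $n$. Its $F$-polynomials converge coefficientwise to a series $F$, and its image in $\El$ is $\Psi\cdot F(A_v^{-1})$, where $\Psi=[\lambda]\prod_v\Psi_v^{g_v}$ for some $\lambda$.
\end{itemize}

The next statement is the monoidal categorification conjecture of \cite{GHL1,GHL2}. In types $ADE$ it was known for finite-dimensional modules, by \cite{KKOP,GHL1}, and for the $Q$-variables, by \cite{KLLPW}.

\begin{thm}
Every cluster monomial of $\mathcal A_{w_0}$ is the class of a simple module over a shifted quantum affine algebra.
\end{thm}

\begin{proof}
Let $g$ and $\Psi$ be as in (b), and let $\nu$ be supported on $\{0\}\sqcup\Gamma$. By Corollary \ref{cluster}, the coefficient of $F$ at $\nu$ is $m_\nu(b^{(n)},g)$ for large $n$. By (a), this equals $m_\nu(b(\Psi))$. For all other $\nu$, Lemma \ref{basic}(iii) gives $m_\nu(b(\Psi))=0$. So the cluster monomial equals $\LL(\Psi)$, by Proposition \ref{char}.
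\end{proof}

\subsection{The Kazhdan--Lusztig algorithm}

Let $\mathcal C_\Z$ be the Hernandez--Leclerc category of finite-dimensional $U_q(\widehat\g)$-modules with integral spectral parameters. Its simple modules $L(M)$ are indexed by dominant monomials, and $\chi_q(L(M))=\LL(M)$. The algorithm of \cite{Na,H1} produces a $(q,t)$-character $L_t(M)$. Hernandez conjectured that its value $L_1(M)$ at $t=1$ is $\chi_q(L(M))$ \cite[Conjecture 7.3]{H1}.

This is Nakajima's theorem \cite{Na} in types $ADE$. It is also known in type $B$ \cite{FHOO1}, in type $C$ \cite{FQ}, and for reachable modules \cite{FHOO2}. A conditional approach through shuffle algebras is proposed in \cite{QT}. We use the following results of \cite{HL} and \cite[Sections 4--6]{FHOO2}, specialized at $t=1$.
\begin{itemize}
\item[(c)] Every simple module of $\mathcal C_\Z$ lies in one of the monoidal subcategories $\mathcal C_{\leq\xi}$. To such a subcategory corresponds a subset $S\subset\Gamma$, and the truncated $q$-character of $L(M)$ keeps the terms $MA^{-\nu}$ with $\nu$ supported on $\{0\}\sqcup S$. Truncation is injective on $K_0(\mathcal C_{\leq\xi})$ and identifies it with the cluster algebra of $b^\circ|_S$. The initial variable $x_v$ is $\Psi_v$ times a monomial containing no $\Psi_{v'}$ with $v'\in S$. Moreover $\hat y_v=A_v^{-1}$, and each $M$ is a Laurent monomial in the $x_v$.
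\item[(d)] Let $\g'$ be the simply-laced algebra obtained by unfolding $\g$. There is a ring isomorphism $K_0(\mathcal C'_{\leq\xi'})\to K_0(\mathcal C_{\leq\xi})$ that maps the set of all $L_1(M')$ onto the set of all $L_1(M)$. There are exhaustions of $S'$ and $S$ by increasing finite sets $S'_n$ and $S_n$ with the following property. For each $n$, the isomorphism takes the initial seed with mutable vertices $S'_n$ to a seed obtained by mutations and relabeling from the initial seed with mutable vertices $S_n$.
\end{itemize}

\begin{thm}
For every simple Lie algebra $\g$ and every simple module $L(M)$ in $\mathcal C_\Z$, we have $L_1(M)=\chi_q(L(M))$.
\end{thm}

\begin{proof}
By (d) and Nakajima's theorem, $L_1(M)$ is the image of the class of a simple module $L(M')$ for $\g'$. By (c) and Proposition \ref{char}, the truncated $q$-character of $L(M')$ is a finite sum of the form \eqref{Phi}. For large $n$ it belongs to the finite seed of (d) and involves only the $\hat y_v$ with $v\in S'_n$. By (d) and Corollary \ref{cluster}, the truncation of $L_1(M)$ therefore equals
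$$x^g\sum_\nu m_\nu(b^\circ,g)\,A^{-\nu}$$
for some $g$, where $\nu$ is supported on $\{0\}\sqcup S_n$. The highest monomial is $x^g=M$, so $g_v$ is the exponent of $\Psi_v$ in $M$ for $v\in S$. Letting $n$ grow and using Proposition \ref{char}, we find that $L_1(M)$ and $\chi_q(L(M))$ have the same truncation. By (c), they are equal.
\end{proof}

\end{document}
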